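\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}

\def \R {\mathbb{R}}
\def \Z {\mathbb{Z}}
\def \P {\mathbb{P}}
\def \E {\mathbb{E}}
\def \F {\mathcal{F}}
\def \G {\mathcal{G}}
\def \w {\omega}
\def \SL {\mathrm{SL}}
\def \dist {\operatorname{dist}}

\title[Strong equidistribution of expanding translates]{Strong equidistribution of expanding translates of positive entropy measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be a probability measure on $[0,1)$ which is invariant and ergodic under multiplication by an integer $n\geq 2$ and has positive entropy. Place $\mu$ on an arbitrary horocycle of a finite volume quotient of $\SL_2(\R)$ and push it by the geodesic flow $a_t$. We show that these translates converge to the Haar measure as $t\to\infty$, with no averaging in $t$. In particular no mass escapes, which answers, for the circle, a question of Einsiedler, Fishman and Shapira.

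The same holds in every real base $\beta>1$, and the translates are mixing of all orders. We assume no self-similarity, doubling or Fourier decay. The proof compares the translates at two distant times and uses a rigidity theorem for measures which are not assumed to be invariant.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Averaged equidistribution of expanding translates}
Let $G=\SL_2(\R)$, let $\Gamma$ be a lattice in $G$, and let $m_X$ be the Haar probability measure on $X=G/\Gamma$. Put
$$u(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad U=\{u(s)\colon s\in\R\}.$$
We say that a probability measure $\nu$ on $\R$ is \emph{strongly equidistributed} at $y\in X$ if
\begin{equation}\label{strong}
\lim_{t\to\infty}\int f(a_tu(s)y)\,d\nu(s)=\int_Xf\,dm_X\qquad\text{for all }f\in C_c(X).
\end{equation}
If (\ref{strong}) holds in the Ces\`aro sense, we say that $\nu$ is \emph{equidistributed on average} at $y$.

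Since $a_tu(s)y=u(e^ts)a_ty$, the integral in (\ref{strong}) is an average of the horocycle flow over a dilate of $\nu$, centered at the moving point $a_ty$. For a fixed typical center and any ergodic flow, Sun \cite{Sun} showed that the dilates of $\nu$ equidistribute along a set of times of density one exactly when $\nu$ has no atoms. With a moving center this fails, as one sees by taking $y=\SL_2(\Z)$ and any measure carried by the badly approximable numbers. Some structure of $\nu$ is therefore needed.

A natural choice is invariance under $T_ns=ns\bmod 1$. Let $\mu$ be $T_n$-invariant and ergodic with positive entropy, and let $y=\Gamma=\SL_2(\Z)$. Einsiedler, Fishman and Shapira \cite{EFS} used Lindenstrauss's measure classification \cite{L} to prove that $\mu$-almost every orbit $(a_tu(s)y)_{t\geq0}$ is dense, provided that no mass escapes on average. In the remarks closing their Section 1.3, they ask whether the invariance of $\mu$ rules out escape of mass, on average or even without averaging. Shi \cite{Shi} proved that $\mu$ is equidistributed on average if it is also friendly in the sense of \cite{KLW}. His theorem is modeled on that of Johnson and Rudolph \cite{JR} on the averages of $(T_q^k)_*\mu$, and the time average is what makes measure classification applicable. The pointwise theorems of Simmons and Weiss \cite{SW} for self-similar measures, and of Prohaska and Sert \cite{PS} for Markov measures, also yield (\ref{strong}) only on average.

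\subsection{Strong equidistribution of expanding translates}
Removing the average has so far required much more structure. Khalil and Luethi \cite{KL} did so for a class of rational self-similar measures of large dimension, and Datta and Jana \cite{DJ} under hypotheses on the Fourier transform. B\'enard, He and Zhang \cite{BHZ} treated all non-atomic self-similar measures on the line. See \cite{Shao,Zhang} for extensions to images of self-similar measures and to certain self-affine measures. These results come with a rate. They rely on an exact or approximate convolution structure or on Fourier estimates, and a general $T_n$-invariant measure has neither. Positive entropy appears in a related way in the recent work of Aka and Gonen Cohen \cite{AG} on Hecke neighbours, where the measures are invariant under the geodesic flow.

We show that positive entropy alone is enough. For real $\beta>1$, let $T_\beta s=\beta s\bmod 1$ on $[0,1)$.

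\begin{thm}\label{main}
Let $\beta>1$ and let $\mu$ be a $T_\beta$-invariant ergodic probability measure with positive entropy. Then for every lattice $\Gamma$ and every $y\in G/\Gamma$, the measure $\mu$ is strongly equidistributed at $y$. So is every probability measure which is absolutely continuous with respect to $\mu$.
\end{thm}

The limit is a probability measure, so there is no escape of mass along any sequence of times. This answers both forms of the question of \cite{EFS} for $T_n$. Their question also covers automorphisms of the $2$-torus, which we do not treat. We obtain no rate of convergence.

Theorem \ref{main} is a special case of a result on stationary digit sequences. A \emph{digit system} consists of a number $\beta>1$, a finite set $D\subset\R$, and a probability measure $\P$ on $\Omega=D^{\Z}$ which is invariant and ergodic under the shift $(T\w)_i=\w_{i+1}$. Let
$$x(\w)=\sum_{i\geq1}\w_i\beta^{-i},\qquad \F_k=\sigma(\w_i\colon i\leq k),$$
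and let $\mu_\w$ be the conditional law of $x$ given $\F_0$. We call the system \emph{diffuse} if $\mu_\w$ has no atoms for $\P$-a.e.\ $\w$.

\begin{thm}\label{main2}
For every diffuse digit system, every $y\in X$ and every $f\in C_c(X)$,
$$\lim_{L\to\infty}\ \sup_{t\geq L\log\beta}\ \E\Bigl|\,\E\bigl(f(a_tu(x)y)\,\big|\,\F_{\lfloor t/\log\beta\rfloor-L}\bigr)-\int_Xf\,dm_X\Bigr|=0.$$
\end{thm}

\begin{cor}\label{mixing}
For every diffuse digit system, $\psi\in L^1(\P)$, $y_1,\dots,y_k\in X$ and $f_1,\dots,f_k\in C_c(X)$, we have
$$\E\Bigl(\psi\prod_{i=1}^kf_i(a_{t_i}u(x)y_i)\Bigr)\longrightarrow\E(\psi)\prod_{i=1}^k\int_Xf_i\,dm_X$$
as $\min(t_1,t_2-t_1,\dots,t_k-t_{k-1})\to\infty$.
\end{cor}

\begin{example}
The numbers whose ternary expansion contains no square $ww$ form a closed $T_3$-invariant set of positive entropy. Theorem \ref{main} applies to each of its ergodic measures of maximal entropy. By Proposition \ref{app}, the points $(j+\sqrt{-1})/3^m$, where $j$ runs over the square-free words of length $m$ weighted by such a measure, equidistribute on the modular surface as $m\to\infty$.
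\end{example}

The entropy assumption cannot be weakened to the absence of atoms.

\begin{prop}\label{sharp}
Let $n\geq2$ and $y=\Gamma=\SL_2(\Z)$. There is an atomless $T_n$-invariant ergodic probability measure whose translates lose all their mass along some sequence $t_k\to\infty$.
\end{prop}

The proof shares an idea with \cite{Sun}: square the average, so that it becomes an average over pairs, and show that only a negligible set of pairs near the diagonal can obstruct equidistribution. Sun applies this to pairs of points of the measure, and so loses a set of times. We apply it to pairs of \emph{times}, much as in the theorem of Blum and Hanson \cite{BH}. By stationarity, the translates at all times can be realized over the same digit sequence $\w$. The square of any subsequential limit, relative to $\w$, is then a limit of joint laws at two distant times. We show that these stay away from the diagonal, with a power saving. The limit therefore has fibers of positive dimension across the horocycles, and this forces it to be $U$-invariant. Sun's argument in its original form then gives Theorem \ref{main2}.

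Several other ideas are borrowed. Conditioning on the past digits follows the work on Host's theorem in \cite{HS,Ho}. The shearing argument is due to Ratner \cite{R}, and its use along singular leafwise measures is Lindenstrauss's low entropy method \cite{L}. Reverse martingales play the same role as in \cite{BQ}, and the passage from positive dimension to equidistribution parallels \cite{BHZ}. In our setting the limit is not known to be invariant or stationary, so it cannot be flowed to a convenient scale as in \cite{L}. We find such a scale by a covering argument instead.

\subsection{Organization of the paper}
Section \ref{s2} shows that a diffuse digit system rarely hits a small target chosen from its past. Section \ref{s3} contains the rigidity theorem. In Section \ref{s4} we prove that the translates stay away from the cusps and from each other. Theorem \ref{main2} and Corollary \ref{mixing} are proved in Section \ref{s5}. Section \ref{s6} discusses which systems are diffuse, proves Theorem \ref{main} and Proposition \ref{sharp}, and gives arithmetic applications.

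\section{Small targets in diffuse digit systems}\label{s2}

\begin{conv}
In Sections \ref{s2}--\ref{s5} we fix a diffuse digit system, the lattice $\Gamma$ and a point $y_0\in X$. Constants may depend on these data. We write
$$a=a_{\log\beta},\qquad x_k=x\circ T^k,\qquad b=\frac{\max_{d\in D}|d|}{\beta-1},\qquad I=[-b,b].$$
Thus $x_k\in I$, $\beta x_k=\w_{k+1}+x_{k+1}$ and $au(s)a^{-1}=u(\beta s)$. The conditional law of $x_k$ given $\F_k$ is $\mu_{T^k\w}$.
\end{conv}

For $q\in\mathbb{N}$, let $\Omega_q\in\F_0$ be the set of $\w$ such that $\mu_\w(J)\leq1/2$ for every interval $J$ of length at most $2(2b+1)\beta^{-q}$. Since the system is diffuse, we may fix $q$ with $\P(\Omega_q)>1/2$. We say that the window $[i,i+k)$ is \emph{regular} if $T^j\w\in\Omega_q$ for at least $k/2$ of the integers $j$ in it.

\begin{lem}\label{target}
If $p$ is a real $\F_i$-measurable random variable and $k\geq0$, then
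$$\P\bigl(|x_i-p|\leq\beta^{-k}\text{ and }[i,i+k)\text{ is regular}\bigr)\leq2^{-\lfloor k/2q\rfloor}.$$
\end{lem}
\begin{proof}
We may take $i=0$. The truncation $x^{(j)}=x-\beta^{-j}x_j$ is $\F_j$-measurable, and hence so is the event $E_j=\{|x^{(j)}-p|\leq(b+1)\beta^{-j}\}$. If $|x-p|\leq\beta^{-k}$, then $E_j$ holds for all $0\leq j\leq k$. On $E_{j+q}$ we have $|x-p|\leq(2b+1)\beta^{-j-q}$, that is,
$$|x_j-\beta^j(p-x^{(j)})|\leq(2b+1)\beta^{-q}.$$
Therefore $\P(E_{j+q}\mid\F_j)\leq1/2$ whenever $T^j\w\in\Omega_q$.

Let $\sigma_1$ be the first $j\geq0$ with $T^j\w\in\Omega_q$, and let $\sigma_{l+1}$ be the first such $j\geq\sigma_l+q$. These are almost surely finite stopping times, and $E_{\sigma_l+q}\in\F_{\sigma_{l+1}}$. Conditioning successively gives $\P(\bigcap_{l\leq N}E_{\sigma_l+q})\leq2^{-N}$. If $[0,k)$ is regular, then $[0,k-q]$ contains more than $k/2-q$ visits to $\Omega_q$, and each of them lies in some $[\sigma_l,\sigma_l+q)$. So $\sigma_l+q\leq k$ for all $l\leq\lfloor k/2q\rfloor$, and the lemma follows.
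\end{proof}

Let $A_R$ be the set of $\w$ for which $[-j,-j+\lfloor j/100\rfloor)$ is regular for all $j\geq R$. By the ergodic theorem for $T^{-1}$, the number of visits to $\Omega_q$ in this window is $(\P(\Omega_q)+o(1))j/100$ almost surely. Hence
\begin{equation}\label{AR}
\P(A_R)\to1\quad\text{as }R\to\infty.
\end{equation}
Summing Lemma \ref{target} over $j$ gives the following.

\begin{lem}\label{hit}
There exist $C,c>0$ with the following property. For each $j\geq0$, let $S_j\subset\R$ be an $\F_{-j}$-measurable random set with at most $N$ points. Then for all $L\geq R$,
$$\P\bigl(A_R\cap\{\dist(x_{-j},S_j)\leq\beta^{-j/100}\text{ for some }j\geq L\}\bigr)\leq CNe^{-cL}.$$
\end{lem}

\section{Adapted measures and a rigidity theorem}\label{s3}

\subsection{Adapted measures}
Let $\lambda$ be a probability measure on $\Omega\times X$ with first marginal $\P$, and let $\lambda_\w$ be its fiber measures. For $L\geq0$ put
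$$W_L(\w,y)=u(-x_{-L}(\w))a^{-L}y,\qquad\G_L=\sigma(\F_{-L},W_L).$$
Since $W_{L+1}=a^{-1}u(-\w_{-L})W_L$, the $\sigma$-algebras $\G_L$ decrease. Let $\G_\infty$ be their intersection.

\begin{defn}
We say that $\lambda$ is \emph{adapted} if $\E_\lambda(h\mid\G_L)=\E(h\mid\F_{-L})$ for all $L\geq0$ and all bounded Borel functions $h$ on $\Omega$.
\end{defn}

Let $\P^L_\w$ be the conditional measures of $\P$ given $\F_{-L}$. We have $y=a^Lu(x_{-L})W_L$. So if $\lambda$ is adapted, its conditional measure given $\G_L$ at $(\w,y)$ is the law of
\begin{equation}\label{resample}
(\w',u(\Delta)y),\qquad\text{where }\w'\sim\P^L_\w\text{ and }\Delta=\beta^L\bigl(x_{-L}(\w')-x_{-L}(\w)\bigr).
\end{equation}
In other words, it is a dilate of $\rho_L(\w):=\mu_{T^{-L}\w}$ placed on the horocycle of $y$.

Let $\eta_L(\w,y)$ be the law of $(x_{-L}(\w'),\w',u(\Delta)y)$ on $I\times\Omega\times X$, with $\w'$ and $\Delta$ as in (\ref{resample}). Let $\Lambda(\w,y)$ be the conditional measure of $\lambda$ given $\G_\infty$. It is a probability measure on $\Omega\times X$. Fix a metric for the vague topology on the compact space of sub-probability measures on $I\times\Omega\times X$.

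\begin{lem}\label{indep}
If $\lambda$ is adapted, then $\dist\bigl(\eta_L(\w,y),\rho_L(\w)\times\Lambda(\w,y)\bigr)\to0$ as $L\to\infty$, for $\lambda$-a.e.\ $(\w,y)$.
\end{lem}
\begin{proof}
By separability it suffices to fix $\psi\in C(I)$ and $F\in C_c(\Omega\times X)$, put $\bar F=\E_\lambda(F\mid\G_\infty)$, and show that almost surely
$$\E_\lambda\bigl(\psi(x_{-L})(F-\bar F)\mid\G_L\bigr)\to0.$$
Replace $x_{-L}$ by $\sum_{i=1}^j\w_{-L+i}\beta^{-i}$. The error tends to $0$ as $j\to\infty$, uniformly in $L$. The new variable is $\G_{L-j}$-measurable. So for $L\geq L_1+j$, the new expression is at most
$$\|\psi\|_\infty\,\E_\lambda(M_{L_1}\mid\G_L),\qquad\text{where }M_{L_1}=\sup_{L'\geq L_1}\bigl|\E_\lambda(F\mid\G_{L'})-\bar F\bigr|.$$
By the reverse martingale theorem, this bound tends to $\|\psi\|_\infty\E_\lambda(M_{L_1}\mid\G_\infty)$ as $L\to\infty$, and $M_{L_1}$ decreases to $0$ almost surely. Let $L_1\to\infty$, and then $j\to\infty$.
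\end{proof}

\subsection{Rigidity of adapted measures}
We measure distances across the horocycles by means of the open sets
$$B_L=\{g\in G\colon|g_{12}|<1,\ |g_{22}-1|<\beta^{-L},\ |g_{21}|<\beta^{-2L}\}.$$
Their shape comes from the formula
\begin{equation}\label{shear}
u(\Delta)gu(-\Delta)=\begin{pmatrix}g_{11}+\Delta g_{21}&g_{12}+\Delta(g_{22}-g_{11})-\Delta^2g_{21}\\g_{21}&g_{22}-\Delta g_{21}\end{pmatrix}.
\end{equation}

\begin{thm}\label{rigid}
Let $\lambda$ be adapted, and suppose that for $\P$-a.e.\ $\w$,
\begin{equation}\label{dim}
\limsup_{L\to\infty}\frac1L\log\ (\lambda_\w\times\lambda_\w)\{(y,y')\colon y'\in B_Ly\}<0.
\end{equation}
Then $\lambda$ is invariant under $(\w,y)\mapsto(\w,u(s)y)$ for every $s\in\R$.
\end{thm}
\begin{proof}
Let $U$ act on $\Omega\times X$ through the second coordinate. Since $\lambda=\int\Lambda\,d\lambda$, it suffices to show that $\Lambda(\w,y)$ is $U$-invariant almost surely. Suppose that it is not.

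\textbf{Step 1: local coordinates.} The space $X$ is covered by countably many open boxes $O$, each parametrized injectively by
$$y=u(s)\begin{pmatrix}1/w&0\\wr&w\end{pmatrix}y_*,\qquad|s|,\ |w-1|,\ |r|<\epsilon,$$
with $y_*\in X$ and $\epsilon$ small. On $O$ consider the pseudometric
$$d(y,y')=\max(|w-w'|,|r-r'|^{1/2}).$$
For $y,y'\in O$ we have $y'=gy$, where
$$g=u(s')\begin{pmatrix}w/w'&0\\\varrho&w'/w\end{pmatrix}u(-s),\qquad\varrho=ww'(r'-r).$$
Thus $g_{21}=\varrho$, $g_{11}=w/w'+s'\varrho$, $g_{22}=w'/w-s\varrho$ and $|g_{12}|<1$. When $d=d(y,y')$ is small, it follows that
\begin{equation}\label{comp}
|g_{11}-1|+|g_{22}-1|=O(d),\qquad\max(|g_{22}-g_{11}|,|g_{21}|^{1/2})\asymp d.
\end{equation}
In particular, there is a constant $L_*$ such that $d(y,y')\leq\beta^{-L}$ implies $y'\in B_{L-L_*}y$ for all large $L$.

By the theorems of Lusin and Egorov, there are a box $O$ and a compact set $K\subset\Omega\times O$ with $\lambda(K)>0$ on which the following hold: $\Lambda$ is continuous, $\Lambda$ is nowhere $U$-invariant, and the convergence in Lemma \ref{indep} is uniform.

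By inner regularity, for each $k$ there is a compact set $\mathcal K_k$ of atomless probability measures on $I$ with $\P(\mu_\w\in\mathcal K_k)>1-1/k$. By the ergodic theorem, for a.e.\ $\w$ the set
$$\mathcal N_k=\{L\geq1\colon\rho_L(\w)\in\mathcal K_k\}$$
has density greater than $1-1/k$ for every $k$. Fix such an $\w$ which satisfies (\ref{dim}) and for which $K_\w=\{y\colon(\w,y)\in K\}$ has positive $\lambda_\w$-measure.

\textbf{Step 2: finding a good scale.} We claim that if $k$ is large, then for infinitely many $L\in\mathcal N_k$ there exist $y,y'\in K_\w$ with
\begin{equation}\label{scale}
\beta^{-L-1}<d(y,y')\leq\beta^{-L}.
\end{equation}
Suppose that this fails for some $k$. Every Borel set of $d$-diameter at most $\beta^{-L}$ splits into at most $M=\lceil\beta\rceil\lceil\beta^2\rceil$ Borel sets of $d$-diameter at most $\beta^{-L-1}$. For a subset of $K_\w$ and a large $L\in\mathcal N_k$, no splitting is needed. Hence for all large $L$, the set $K_\w$ has a Borel partition into at most $M^{2L/k}$ sets of $d$-diameter at most $\beta^{-L}$. By the Cauchy--Schwarz inequality,
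$$(\lambda_\w\times\lambda_\w)\{(y,y')\colon y'\in B_{L-L_*}y\}\geq\lambda_\w(K_\w)^2M^{-2L/k}.$$
For large $k$ this contradicts (\ref{dim}), which proves the claim.

\textbf{Step 3: shearing.} Fix a large $k$. Take $L_p\to\infty$ in $\mathcal N_k$ and points $y_p,y_p'\in K_\w$ satisfying (\ref{scale}) with $L=L_p$. Passing to a subsequence, we may assume that $y_p\to y$, $y_p'\to y'$ and $\rho_{L_p}(\w)\to\rho\in\mathcal K_k$. Put $\Lambda=\Lambda(\w,y)$ and $\Lambda'=\Lambda(\w,y')$. By the choice of $K$,
$$\eta_{L_p}(\w,y_p)\to\rho\times\Lambda,\qquad\eta_{L_p}(\w,y'_p)\to\rho\times\Lambda'.$$
The limits are probability measures, so the convergence is weak.

Write $y_p'=g_py_p$ as in Step 1, and set
$$h_p(s)=u(\Delta)g_pu(-\Delta),\qquad\Delta=\beta^{L_p}(s-x_{-L_p}(\w)),\quad s\in I.$$
By definition, $\eta_{L_p}(\w,y_p')$ is the image of $\eta_{L_p}(\w,y_p)$ under $(s,\w',z)\mapsto(s,\w',h_p(s)z)$. We now use (\ref{shear}), (\ref{comp}) and (\ref{scale}). The diagonal entries of $h_p(s)$ tend to $1$ and its lower left entry tends to $0$, uniformly on $I$. Its upper right entry is a polynomial of degree at most $2$ in $s-x_{-L_p}(\w)$. The coefficients are bounded, and the larger of the linear and quadratic coefficients is bounded away from $0$ in absolute value. Along a further subsequence, therefore, $h_p(s)\to u(Q(s))$ uniformly on $I$, where $Q$ is a nonconstant polynomial.

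It follows that $(s,\w',z)\mapsto(s,\w',u(Q(s))z)$ maps $\rho\times\Lambda$ to $\rho\times\Lambda'$. This means that $u(Q(s))\Lambda=\Lambda'$ for $\rho$-a.e.\ $s$. Since $\rho$ has no atoms, $Q$ takes uncountably many values on every set of full $\rho$-measure. The stabilizer of $\Lambda$ in $U$ is thus an uncountable closed subgroup, so it equals $U$. As $(\w,y)\in K$, this is a contradiction.
\end{proof}

\section{Non-divergence and separation of translates}\label{s4}

For $0\leq j\leq m$ define random points of $X$ by
$$Y_m=a^mu(x_{-m})y_0,\qquad Y_m^j=a^{-j}Y_m,\qquad Z_m^j=u(-x_{-j})Y_m^j.$$
Then $Y_m\circ T^m=a^mu(x)y_0$, so the law of $Y_m$ is the translate at time $m\log\beta$. Also $Y_m^j=Y_{m-j}\circ T^{-j}$. Finally,
\begin{equation}\label{past}
Z_m^j=u\Bigl(\sum_{-m<i\leq-j}\w_i\beta^{-j-i}\Bigr)a^{m-j}y_0\quad\text{is }\F_{-j}\text{-measurable}.
\end{equation}
We will show that $Y_m$ can come close to a cusp, or to another $Y_{m'}$, only by hitting a small target at an earlier time. The method is in the spirit of \cite{KLW}, with Lemma \ref{hit} in place of a decay condition.

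\subsection{Non-divergence}
We use the standard description of the cusps. There is a $\Gamma$-invariant set $V=-V\subset\R^2\setminus\{0\}$, empty if $X$ is compact, with the following properties. Write $V(g\Gamma)=gV$ and $\delta(y)=\min(\{1\}\cup\{|v|\colon v\in V(y)\})$. Then:
\begin{itemize}
\item $\delta$ is continuous and positive, and $\{\delta\geq\epsilon\}$ is compact for every $\epsilon>0$;
\item $|\det(v,v')|\geq1$ whenever $v,v'\in V$ and $v'\neq\pm v$.
\end{itemize}
For $\Gamma=\SL_2(\Z)$, one takes the primitive integer vectors. By the second property, the number of vectors of $V(y)$ in a given ball is bounded independently of $y$. Hence the sets
$$S(z)=\{-w_1/w_2\colon w\in V(z),\ w_2\neq0,\ |w|\leq(1+b)\beta^{1/2}\},\qquad z\in X,$$
have bounded cardinality.

\begin{lem}\label{cusp}
Let $r$ be sufficiently large, let $0\leq i\leq m$, and suppose that $\delta(Y_m^i)\leq\beta^{-r}$. Then there exists $j$ with $i+r\leq j\leq m$ and $\dist(x_{-j},S(Z_m^j))\leq\beta^{-(j-i)/2}$.
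\end{lem}
\begin{proof}
Let $\delta_0=\min_{s\in I}\delta(u(s)y_0)$, and assume that $\beta^{-r}<\delta_0/2$. Take $v\in V(Y_m^i)$ with $|v|\leq\beta^{-r}$. For $i\leq j\leq m$, the vector
$$v^j=(\beta^{-(j-i)/2}v_1,\ \beta^{(j-i)/2}v_2)$$
belongs to $V(Y_m^j)$. Since $Y_m^m=u(x_{-m})y_0$, we have $|v^m|\geq\delta_0$, and so $|v^m_2|\geq\delta_0/2$.

Let $j$ be the least index with $|v_2^j|\geq\delta_0/2$. Then $j-i\geq2r-O(1)\geq r$ and $|v^j|\leq\beta^{1/2}$. The vector $w=u(-x_{-j})v^j$ lies in $V(Z_m^j)$, has norm at most $(1+b)\beta^{1/2}$, and satisfies
\[|x_{-j}+w_1/w_2|=|v_1^j/v_2^j|\leq\beta^{-(j-i)/2}.\qedhere\]
\end{proof}

\begin{prop}\label{tight}
The laws of the points $Y_m^j$ and $Z_m^j$, $0\leq j\leq m$, form a tight family.
\end{prop}
\begin{proof}
Apply Lemma \ref{cusp} with $i=0$. Then apply Lemma \ref{hit} with $S_j=S(Z_m^j)$ for $j\leq m$ and $S_j=\emptyset$ for $j>m$, which is allowed by (\ref{past}). For large $r$ and all $m$ we get
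$$\P(\delta(Y_m)\leq\beta^{-r})\leq\P(\Omega\setminus A_r)+O(e^{-cr}).$$
This tends to $0$ by (\ref{AR}). The point $Y_m^j$ has the law of $Y_{m-j}$, and $Z_m^j\in u(I)Y_m^j$.
\end{proof}

\subsection{Separation}
We first show that a long trajectory is unlikely to pass very close to the starting point of a shorter one. Write $N(\epsilon)=\{h\in G\colon\|h-\mathrm{Id}\|\leq\epsilon\}$.

\begin{lem}\label{birth}
For every $C_0>0$,
$$\P\bigl(Y_{m'}^m\in N(C_0\beta^{-m/3})u(x_{-m})y_0\bigr)\to0\quad\text{as }\min(m,m'-m)\to\infty.$$
\end{lem}
\begin{proof}
Let $J=\lfloor\min(m/6,m'-m)\rfloor$ and $Z=Z_{m'}^{m+J}$. Conjugation by $a^{-J}$ maps $N(C_0\beta^{-m/3})u(I)$ into $N(C_1\beta^{-J})$ for some constant $C_1$. So the event in question implies that
$$u(x_{-m-J})Z\in N(C_1\beta^{-J})a^{-J}y_0.$$

Fix a compact set $K\subset X$ and let $z\in K$. Suppose that $s,s'\in I$ are such that $u(s)z$ and $u(s')z$ both lie in $N(C_1\beta^{-J})a^{-J}y_0$. Then $u(s-s')h$ fixes $u(s)z$ for some $h\in N(O(\beta^{-J}))$. The stabilizers of the points of $u(I)K$ are uniformly discrete. So if $J$ is large and $|s-s'|$ is below a constant depending on $K$, then $u(s'-s)=h$ and $|s-s'|=O(\beta^{-J})$. The set of such $s$ is therefore covered by $N_K$ intervals of length $C_K\beta^{-J}$, with $N_K$ and $C_K$ independent of $z$ and $J$.

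Since $Z$ is $\F_{-m-J}$-measurable, the probability to be estimated is at most
$$\P(Z\notin K)+N_K\,\E\Bigl(\sup_{s\in\R}\mu_\w([s,s+C_K\beta^{-J}])\Bigr).$$
The second term tends to $0$ as $J\to\infty$, because the system is diffuse. The first is uniformly small for large $K$, by Proposition \ref{tight}.
\end{proof}

\begin{prop}\label{sep}
There exist $C,c,L_0>0$ such that for all $L\geq\max(R,L_0)$,
$$\limsup_{\min(m,m'-m)\to\infty}\P\bigl(A_R\cap\{Y_{m'}\in B_LY_m\}\bigr)\leq Ce^{-cL}.$$
\end{prop}
\begin{proof}
Suppose that $Y_{m'}=gY_m$ with $g\in B_L$. Let $\ell\in[L,\infty]$ be the supremum of the integers $\ell'$ with $g\in B_{\ell'}$. For $j\leq m$ we have $Y_{m'}^j=g^{(j)}Y_m^j$, where
$$g^{(j)}=a^{-j}ga^j=\begin{pmatrix}g_{11}&\beta^{-j}g_{12}\\\beta^jg_{21}&g_{22}\end{pmatrix},\qquad g_{11}=\frac{1+g_{12}g_{21}}{g_{22}}.$$
If $\ell>2m/3$, then $\|g^{(m)}-\mathrm{Id}\|=O(\beta^{-m/3})$. By Lemma \ref{birth}, the probability of this case tends to $0$.

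Assume from now on that $\ell\leq2m/3$. Let $\mathcal J$ be the set of integers in $[5\ell/4,3\ell/2]$. We will find $j\in[L,m]$ with
\begin{equation}\label{goal}
\dist\bigl(x_{-j},\,S(Z_m^j)\cup S'(Z_m^j,Z_{m'}^j)\bigr)\leq\beta^{-j/100},
\end{equation}
where $S'(z,z')$ is a set of bounded cardinality, defined below, which depends in a Borel way on $(z,z')$ alone. The proposition then follows from (\ref{past}) and Lemma \ref{hit}.

\textbf{Case 1:} $\delta(Y_m^j)<\beta^{-1/2}$ for all $j\in\mathcal J$. If $v\in V(Y_m^j)$ has norm less than $\beta^{-1/2}$, then $a^{-1}v\in V(Y_m^{j+1})$ has norm less than $1$. Up to sign there is at most one such vector, by the determinant bound. So a single vector remains short throughout $\mathcal J$.

Let $i$ be a middle point of $\mathcal J$. Its distance to both ends is at least $\ell/8-2$. Comparing each coordinate of the short vector with its value at the appropriate end gives
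$$\delta(Y_m^i)\leq\sqrt2\,\beta^{1-\ell/16}\leq\beta^{-\ell/20},$$
provided that $L_0$ is large. Lemma \ref{cusp} yields $j\in[i+\ell/20,m]$ with $\dist(x_{-j},S(Z_m^j))\leq\beta^{-(j-i)/2}$. Since $i\leq3\ell/2\leq30(j-i)$, we have $(j-i)/2\geq j/62$. This gives (\ref{goal}).

\textbf{Case 2:} $\delta(Y_m^j)\geq\beta^{-1/2}$ for some $j\in\mathcal J$. Then $Z_m^j$ lies in the compact set $K_0=u(I)\{\delta\geq\beta^{-1/2}\}$. The element $h=u(-x_{-j})g^{(j)}u(x_{-j})$ satisfies $hZ_m^j=Z_{m'}^j$. Since $j\leq2\ell$, its norm is at most a constant $C_2$. Let
$$Q_h(s)=h_{12}+s(h_{22}-h_{11})-s^2h_{21}$$
be the upper right entry of $u(s)hu(-s)$.

For $z\in K_0$, define $S'(z,z')$ to be the set of real parts of the complex roots of all nonconstant $Q_{h'}$ with $\|h'\|\leq C_2$ and $h'z=z'$. For $z\notin K_0$, let $S'(z,z')=\emptyset$. The stabilizers of the points of $K_0$ are uniformly discrete, so these sets have bounded cardinality.

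By (\ref{shear}),
$$Q_h(x_{-j})=\beta^{-j}g_{12},\qquad Q_h'(x_{-j})=g_{22}-g_{11},\qquad Q_h''=-2\beta^jg_{21}.$$
As $g\notin B_{\ell+1}$, either $|g_{21}|\geq\beta^{-2\ell-2}$ or $|g_{22}-1|\geq\beta^{-\ell-1}$. In the first case $|Q_h''|\gg\beta^{-\ell}$, since $j\geq\ell$. In the second case $|g_{22}-g_{11}|\gg\beta^{-\ell}$, since $g_{22}-g_{11}=(g_{22}^2-1-g_{12}g_{21})/g_{22}$ and $L_0$ is large. In particular $Q_h$ is nonconstant.

Let $\epsilon$ be the minimum of $1$ and the distance from $x_{-j}$ to the complex roots of $Q_h$. Factoring $Q_h$ shows that
$$\epsilon^2\max\bigl(|Q_h'(x_{-j})|,|Q_h''|\bigr)\leq2|Q_h(x_{-j})|\leq2\beta^{-j}.$$
Hence $\epsilon\ll\beta^{-(j-\ell)/2}\leq\beta^{-j/10}$, which gives (\ref{goal}) when $L_0$ is large.
\end{proof}

\section{Proof of the main theorems}\label{s5}

We use the following theorem of Furstenberg \cite{F} and Dani \cite{D} (see also \cite{R}): every $U$-invariant ergodic probability measure on $X$ is either $m_X$ or is carried by a periodic $U$-orbit.

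\begin{prop}\label{joint}
The law of $(\w,Y_m)$ converges weakly to $\P\times m_X$ as $m\to\infty$.
\end{prop}
\begin{proof}
By Proposition \ref{tight}, it suffices to identify the weak limit $\lambda$ along a sequence $m_p\to\infty$. All the laws have first marginal $\P$, and continuous functions are dense in $L^1(\P)$. So for $h\in L^\infty(\P)$ and bounded continuous $\Phi$ on $\Omega\times X$,
\begin{equation}\label{stable}
\E\bigl(h\,\Phi(\w,Y_{m_p})\bigr)\to\int h\,\Phi\,d\lambda.
\end{equation}

We first check that $\lambda$ is adapted. For $m\geq L$, the point $W_L(\w,Y_m)=Z_m^L$ is $\F_{-L}$-measurable, and the map $W_L$ is continuous. So (\ref{stable}) gives
$$\int h'\bigl(h-\E(h\mid\F_{-L})\bigr)\varphi(W_L)\,d\lambda=0$$
for all bounded $h$, all bounded $\F_{-L}$-measurable $h'$ and all $\varphi\in C_c(X)$, as required.

Next we write the square of $\lambda$ in terms of pairs of times. Let $\varphi,\varphi'\in C_c(X)$. Two applications of (\ref{stable}) give
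\begin{align*}
\lim_{p\to\infty}\lim_{p'\to\infty}\E\bigl(1_{A_R}\varphi(Y_{m_p})\varphi'(Y_{m_{p'}})\bigr)
&=\lim_{p\to\infty}\E\bigl(1_{A_R}\varphi(Y_{m_p})\lambda_\w(\varphi')\bigr)\\
&=\E\bigl(1_{A_R}\lambda_\w(\varphi)\lambda_\w(\varphi')\bigr).
\end{align*}
By uniform approximation, $\varphi\otimes\varphi'$ may be replaced by any function in $C_c(X\times X)$. The set $\{(y,y')\colon y'\in B_Ly\}$ is open. So Proposition \ref{sep} yields, for $L\geq\max(R,L_0)$,
$$\int_{A_R}(\lambda_\w\times\lambda_\w)\{(y,y')\colon y'\in B_Ly\}\,d\P(\w)\leq Ce^{-cL}.$$
By Markov's inequality and the Borel--Cantelli lemma, (\ref{dim}) holds a.e.\ on $A_R$. By (\ref{AR}), it holds a.e.\ on $\Omega$. Theorem \ref{rigid} now shows that almost every $\lambda_\w$ is $U$-invariant.

It remains to exclude periodic orbits. If $u(s)y=y$ with $s\neq0$, then $u(\beta^{-j}s)$ fixes $a^{-j}y$, so $a^{-j}y$ leaves every compact set as $j\to\infty$. Hence for every compact $K\subset X$,
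$$\lambda\{y\text{ is }U\text{-periodic}\}\leq\liminf_{j\to\infty}\lambda\{a^{-j}y\notin K\}\leq\sup_{j\leq m}\P(Y_m^j\notin K).$$
By Proposition \ref{tight}, the right side can be made arbitrarily small. Therefore $\lambda_\w=m_X$ for a.e.\ $\w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take $y_0=y$, and let $f_0=f-\int f\,dm_X$. For $m\geq L$ put
$$e(m,L)=\E\bigl|\E\bigl(f_0(a^mu(x)y_0)\mid\F_{m-L}\bigr)\bigr|.$$
This is nonincreasing in $L$. By stationarity and (\ref{past}), $e(m,L)=\E|\Phi_L(\w,Z_m^L)|$, where
$$\Phi_L(\w,z)=\int f_0(a^Lu(s)z)\,d\mu_{T^{-L}\w}(s).$$
Fix $L$. Each map $W_L(\w,\cdot)$ preserves $m_X$, so by Proposition \ref{joint} the law of $(\w,Z_m^L)$ tends to $\P\times m_X$. The function $\Phi_L$ is bounded. By Lusin's theorem, it is continuous on $\Omega'\times X$ for compact sets $\Omega'$ of measure arbitrarily close to $1$. Since the first marginal is always $\P$, we obtain
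$$\lim_{m\to\infty}e(m,L)=\|\Phi_L\|_{L^1(\P\times m_X)}.$$
We now expand the square as in \cite{Sun}:
$$\|\Phi_L\|^2_{L^2(\P\times m_X)}=\E\iint\bigl\langle f_0\circ u(\beta^L(s-s')),f_0\bigr\rangle_{L^2(m_X)}\,d\mu_\w(s)\,d\mu_\w(s').$$
The horocycle flow is mixing, so the integrand tends to $0$ as $L\to\infty$ whenever $s\neq s'$. The diagonal is null because $\mu_\w$ has no atoms. Thus $\|\Phi_L\|_{L^2}\to0$.

Given $\epsilon>0$, we can therefore choose $L_1$ and then $m_1\geq L_1$ with $e(m,L_1)<\epsilon$ for all $m\geq m_1$. By monotonicity, $e(m,L)<\epsilon$ whenever $m\geq L\geq m_1$. This proves the theorem for $t\in(\log\beta)\mathbb N$. For general $t$, write $a_t=a_\tau a^m$ with $0\leq\tau<\log\beta$, and use that $\{f\circ a_\tau\colon0\leq\tau\leq\log\beta\}$ is compact in the uniform norm.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mixing}]
By approximation we may assume that $\psi$ is bounded and $\F_j$-measurable for all large $j$. Let $m_i=\lfloor t_i/\log\beta\rfloor$ and $m_0=0$. In the first $k-1$ factors, replace $x$ by its truncation after $m_{k-1}+j$ digits. This moves each of the points by $u(O(\beta^{-j}))$, so the error tends to $0$ as $j\to\infty$, uniformly in the $t_i$. The product of $\psi$ with these factors is now bounded and $\F_{m_k-L}$-measurable, where $L=m_k-m_{k-1}-j\to\infty$. By Theorem \ref{main2}, the last factor may be replaced by $\int f_k\,dm_X$. Induction on $k$ completes the proof.
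\end{proof}

\section{Diffuse systems and applications}\label{s6}

If the digits are independent and not constant, then $\mu_\w$ is a fixed atomless self-similar measure, and the system is diffuse. In this case strong equidistribution is known, with a rate \cite{BHZ}. The systems needed for Theorem \ref{main} come from $\beta$-expansions.

\begin{proof}[Proof of Theorem \ref{main}]
For $s\in[0,1)$, the digits $\w_i=\lfloor\beta T_\beta^{i-1}s\rfloor$ satisfy $s=\sum_{i\geq1}\w_i\beta^{-i}$. Let $\P$ be the two-sided stationary extension of their law under $\mu$. It is ergodic and has entropy $h=h_\mu(T_\beta)>0$, and $x$ has law $\mu$. By the chain rule and the ergodic theorem, almost surely
$$-\frac1k\log\P\bigl([\w_1\dots\w_k]\mid\F_0\bigr)(\w)=-\frac1k\sum_{i=0}^{k-1}\log\P\bigl([\w_{i+1}]\mid\F_i\bigr)(\w)\longrightarrow h,$$
where the brackets denote the cylinders containing $\w$ at the indicated coordinates. So the conditional law of $(\w_i)_{i\geq1}$ given $\F_0$ almost surely has no atoms. The digits are recovered from $x$ on a set of full measure, and hence the system is diffuse. For $\nu\ll\mu$, apply Corollary \ref{mixing} with $k=1$ and $\psi=\frac{d\nu}{d\mu}\circ x$.
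\end{proof}

The following applications hold along every sequence of times, so they cannot be obtained from equidistribution on average. For Lebesgue measure, (ii) is due to Kesten \cite{K}. We write $\|s\|$ for the distance from $s$ to $\Z$.

\begin{prop}\label{app}
Let $n\geq2$ be an integer, and let $\mu$ be $T_n$-invariant and ergodic with positive entropy.
\begin{enumerate}
\item[(i)] As $m\to\infty$, the measures
$$\sum_{j=0}^{n^m-1}\mu\Bigl(\Bigl[\frac j{n^m},\frac{j+1}{n^m}\Bigr)\Bigr)\,\delta_{(j+\sqrt{-1})/n^m}$$
on $\SL_2(\Z)\backslash\mathbb H$ converge weakly to the normalized hyperbolic area.
\item[(ii)] For $0<\alpha\leq1/2$,
$$\lim_{N\to\infty}\mu\Bigl\{s\colon\min_{1\leq k\leq N}\|ks\|\leq\frac\alpha N\Bigr\}=\frac{12\alpha}{\pi^2}.$$
\item[(iii)] For every $y\in X$ and every sequence $t_k\to\infty$, the set $\{a_{t_k}u(s)y\colon k\geq1\}$ is dense in $X$ for $\mu$-a.e.\ $s$.
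\end{enumerate}
\end{prop}
\begin{proof}
In (i) and (ii) we take $y_0=\Gamma=\SL_2(\Z)$.

(i) By Proposition \ref{joint}, the law of $Z_m^0=u(-x)Y_m$ tends to $m_X$. By (\ref{past}), this law gives mass $\mu([j/n^m,(j+1)/n^m))$ to $a^mu(j/n^m)\Gamma$. The map $g\Gamma\mapsto\Gamma g^{-1}\sqrt{-1}$ sends this point to $(-j+\sqrt{-1})/n^m$. The reflection $z\mapsto-\bar z$ preserves the area, and (i) follows.

(ii) Let $e^{t/2}=N$. The condition on $s$ says that the lattice $a_tu(s)\Z^2$ meets the rectangle $[-\alpha,\alpha]\times(0,1]$. The set of lattices with this property has $m_X$-null boundary, so by Theorem \ref{main} the limit is its $m_X$-measure. A lattice which meets the rectangle has a primitive vector in it. Since $2\alpha\leq1$, almost every lattice has at most one such vector. Siegel's mean value formula for primitive vectors gives the value $2\alpha/\zeta(2)$.

(iii) Let $O\subset X$ be nonempty and open, and let $E$ be the set of $s$ with $a_{t_k}u(s)y\notin O$ for all $k$. If $\mu(E)>0$, then the normalized restriction of $\mu$ to $E$ violates Theorem \ref{main}. Now let $O$ run over a countable base.
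\end{proof}

We end with the sharpness statement. Its proof adapts the category argument by which Badea and Grivaux \cite{BG} disproved Furstenberg's conjecture on the convergence of $(T_q^k)_*\mu$ for atomless $\mu$.

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $\mathcal M$ be the compact space of $T_n$-invariant probability measures on $\R/\Z$. The measures carried by periodic orbits are dense in $\mathcal M$, and the atomless ergodic measures are residual \cite{Sig}. Choose $f_k\in C_c(X)$ with $0\leq f_k\leq1$ and $f_k=1$ on $\{\delta\geq1/k\}$. The set
$$\mathcal M_k=\Bigl\{\mu\in\mathcal M\colon\int f_k(a_tu(s)\Gamma)\,d\mu(s)<\frac1k\text{ for some }t>k\Bigr\}$$
is open. It contains every periodic measure, because periodic points are rational and $a_tu(s)\Gamma$ diverges for rational $s$. By Baire's theorem, $\bigcap_k\mathcal M_k$ contains an atomless ergodic measure, and any such measure has the required property.
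\end{proof}

\end{document}
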